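\documentclass[10pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[top=3cm, bottom=2cm, left=3cm, right=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{re}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Soliton resolution for a non-radial INLS]{Soliton resolution for the non-radial inhomogeneous NLS with a conical weight}
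\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the focusing cubic equation in $H^1(\R^3)$
\[
iu_t+\Delta u+|x|^{-b}\big(x_3/|x|-c\big)_+^{\lambda}\,|u|^2u=0,
\]
which is scale invariant and intercritical. Let $0<c<1$ and $\lambda>1$ be algebraically independent. For all but countably many $b\in(1/2,1)$, we prove that every solution bounded in $H^1$ is the sum of a free wave and a part which converges in $\dot H^1$, as $t\to+\infty$, to the set of standing waves. There is no symmetry assumption, no spectral assumption and no restriction on the mass or the energy. The result extends to a large class of weights with the same behavior at the origin. Its core is a rigidity theorem: the singularity of the weight forces every solution other than a standing wave to radiate.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the long-time behavior of solutions to the inhomogeneous nonlinear Schr\"odinger equation (INLS)
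\begin{equation}\label{INLS}
\begin{cases}
iu_t+\Delta u+a(x)|u|^2u=0,\\
u(0)=u_0\in H^1(\R^3),
\end{cases}
\end{equation}
where $a$ is a real weight. Our main example is
\begin{equation}\label{model}
a_*(x)=|x|^{-b}\Big(\frac{x_3}{|x|}-c\Big)_+^{\lambda},\qquad 0<b<1,\quad -1<c<1,\quad \lambda>1.
\end{equation}
The weight describes a medium whose nonlinear response varies in space (see Genoud and Stuart \cite{GS}). In \eqref{model}, the nonlinear medium fills a solid circular cone.

For $a=a_*$, as for $a=|x|^{-b}$, the map $u\mapsto\rho^{(2-b)/2}u(\rho^2t,\rho x)$ preserves the equation. The critical Sobolev index is $s_c=(1+b)/2\in(0,1)$. For any weight, the mass and the energy
\[
M[u]=\int|u|^2\,dx,\qquad E[u]=\frac12\int|\nabla u|^2\,dx-\frac14\int a|u|^4\,dx
\]
are constant in time. We denote by $\mathcal S$ the set of all $\phi\in H^1(\R^3;\CC)$, including $0$, such that
\begin{equation}\label{standing}
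\Delta\phi-\omega\phi+a|\phi|^2\phi=0\quad\text{for some }\omega\geq0.
\end{equation}
Each of them gives a \textit{standing wave} $e^{i\omega t}\phi$. For $a=a_*$, the symmetric mountain pass theorem provides infinitely many at each frequency $\omega>0$, with arbitrarily large energy. The \textit{soliton resolution conjecture} predicts that standing waves and free waves account for the asymptotics of all bounded solutions.

Let us recall what is known. For $a=|x|^{-b}$, scattering below the ground state is due to Farah and Guzm\'an \cite{FG} and Campos \cite{C} for radial data. The symmetry was removed by concentration-compactness in \cite{MMZ,CFGM}, and by Virial-Morawetz estimates by Murphy \cite{Mu} and by Campos and Cardoso \cite{CC}, whose paper is our starting point. Campos and Murphy \cite{CM} classified the solutions at the threshold. For the radial cubic NLS, Nakanishi and Schlag \cite{NS} went slightly above it. All these arguments use a sign for the virial functional, which is lost at higher energies.

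For solutions of arbitrary size, Tao \cite{T1,T2} separated a free wave from a weakly bound part, and obtained a compact attractor in high dimensions. For recent results in this direction, see Soffer and Wu \cite{SW}, Jia \cite{Jia}, and Hassell, Jia and Wu \cite{HJW}. These works do not identify the bound part, which could be a breather or have more complicated dynamics. Among Schr\"odinger equations, it has been identified in the presence of special structure, such as integrability \cite{BJM} or self-duality \cite{KKO}.

Here we identify it for \eqref{INLS}. Writing $x=(x',x_3)$, we assume that $a$ is locally Lipschitz in $\R^3\setminus\{0\}$ and satisfies the following conditions.
\begin{itemize}
\item[(A1)] $|a(x)|+|x||\nabla a(x)|\lesssim|x|^{-\gamma}$ for some $\gamma\in(1/2,1)$.
\item[(A2)] $a=\mu a_*$ near the origin, for a real constant $\mu\neq0$.
\item[(A3)] The support of $a$ lies in a cone $\{x_3+L\geq\eta|x'|\}$, with $L\geq0$ and $\eta>0$, and does not meet the half-line $\{x'=0,\ x_3<0\}$.
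\end{itemize}
The weight $a_*$ itself satisfies (A1)--(A3) when $0<c<1$ and $1/2<b<1$.

A bounded, weakly continuous function $w:\R\to H^1$ is called \textit{non-radiative} if $e^{-it\Delta}w(t)\rightharpoonup0$ both as $t\to+\infty$ and as $t\to-\infty$. The central result is the classification of such solutions.

\begin{theorem}[Rigidity]\label{rigidity}
Let $c\in(-1,1)$ and $\lambda>1$ be algebraically independent over $\Q$. There is a countable set $\mathcal B$, depending only on $c$ and $\lambda$, with the following property. If $b\in(0,1)\setminus\mathcal B$ and $a$ satisfies \textup{(A1)--(A3)}, then every non-radiative distributional solution to the equation in \eqref{INLS} is a standing wave $e^{i\omega t}\phi$, with $\phi\in\mathcal S$.
\end{theorem}

\begin{re}
The hypothesis holds for almost every $(c,\lambda)$, and for instance for $c=1/e$, $\lambda=e^{\sqrt2}$. No genericity is required of $a$ away from the origin, where it may be non-monotone or change sign. It may also equal $|x|^{-b}$ on an arbitrarily large ball, outside an arbitrarily small neighborhood of one radius.
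\end{re}

As in \cite{CC}, the decay of the weight takes the place of radial symmetry. It shows that non-radiative solutions govern the asymptotics.

\begin{pro}[Asymptotic compactness]\label{compact}
Assume \textup{(A1)}, and let $u$ be a solution to \eqref{INLS} on $[0,+\infty)$ with
\begin{equation}\label{bounded}
\sup_{t\geq0}\|u(t)\|_{H^1}<+\infty.
\end{equation}
Then $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H^1$ as $t\to+\infty$. Every sequence $t_n\to+\infty$ has a subsequence along which $u(t_n)-e^{it_n\Delta}u_+$ converges to $w(0)$, strongly in $\dot H^1$ and weakly in $H^1$, where $w$ is a non-radiative solution.
\end{pro}

Together, these two statements give our main theorem.

\begin{theorem}[Soliton resolution]\label{main}
Let $a$ be as in Theorem \ref{rigidity}, and let $u$ be a solution to \eqref{INLS} satisfying \eqref{bounded}. Then exactly one of the following holds.
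\begin{itemize}
\item[(i)] $u$ scatters: $\|u(t)-e^{it\Delta}u_+\|_{H^1}\to0$ as $t\to+\infty$.
\item[(ii)] There is a non-empty set $\Omega\subset\mathcal S\setminus\{0\}$, compact and connected in $\dot H^1$, such that
\begin{equation}\label{resolution}
\lim_{t\to+\infty}\ \inf_{\phi\in\Omega}\big\|u(t)-e^{it\Delta}u_+-\phi\big\|_{\dot H^s}=0\qquad\text{for all }0<s\leq1.
\end{equation}
Every $\phi\in\Omega$ satisfies $M[\phi]\leq M[u_0]$ and $E[\phi]=E[u_0]-\frac12\|\nabla u_+\|_{L^2}^2$.
\end{itemize}
\end{theorem}

In particular, a bounded solution scatters unless some nonzero standing wave has mass at most $M[u_0]$ and energy at most $E[u_0]$. If $a\leq0$, then \eqref{bounded} is automatic and $\mathcal S=\{0\}$, so all solutions scatter, with no repulsivity condition on $a$.

\begin{re}
We know of no published result of this kind, at arbitrary energy and without symmetry, for a non-integrable NLS with a power nonlinearity. Its limits should be stated as well. The isotropic weight $|x|^{-b}$ is not covered, because we use a region where $a=0$ joining the origin to infinity. The set $\mathcal B$ is not explicit. The bound \eqref{bounded} is a hypothesis, as in \cite{T1,T2} and in the scattering criterion of \cite{CC}. Finally, we do not prove \eqref{resolution} for $s=0$, since some mass might spread with vanishing kinetic energy, and we do not prove that $\Omega$ lies in a single orbit of the symmetry group.
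\end{re}

\begin{re}
The plan of reducing the time spectrum of a limit solution to one point comes from Komech and Komech \cite{KK}, who treated a Klein-Gordon field with a point nonlinearity. There the spectrum is compact, and the Titchmarsh convolution theorem applies; see also Comech \cite{Co}. In our case, a Rellich-type theorem, related to that of \cite{BFHT}, only confines the spectrum to a half-line, and only outside the medium. We recover the missing information at the vertex. This is inspired by the theorem of Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} that corners of linear media always scatter. Countable exceptional sets and deformation arguments appear in that linear theory in \cite{PSV,BP}.

The new step is nonlinear. For irrational $b$, interactions of different orders produce different powers $|x|^{k(2-b)+n}$ at the origin, and each coefficient must have its spectrum in a half-line. We show that these infinitely many conditions leave only one frequency.
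\end{re}

Section 2 collects notation and preliminary estimates. Section 3 studies formal solutions at the vertex and constructs $\mathcal B$. Theorem \ref{rigidity} is proved in Section 4, and Proposition \ref{compact} and Theorem \ref{main} in Section 5.

\section{Notation and basic estimates}

We write $F(u)=a|u|^2u$, $\langle s\rangle=(1+|s|^2)^{1/2}$ and $\CC_+=\{\Im t>0\}$. The $L^2$ inner product is $\langle\cdot,\cdot\rangle$. For $N\in2^{\mathbb Z}$, $\Pi_N$ is a smooth radial Littlewood-Paley projection. We also set
\[
\|H\|_{\mathcal X}=\big\||x|^{\gamma}\nabla H\big\|_{L^{6/5}}+\big\||x|^{\gamma-1}H\big\|_{L^{6/5}}.
\]
By (A1) and the inequalities of H\"older, Hardy and Sobolev,
\begin{equation}\label{tri}
\|af_1f_2f_3\|_{\mathcal X\cap L^1\cap L^{6/5}}\lesssim\|f_1\|_{H^1}\|f_2\|_{H^1}\|f_3\|_{H^1}.
\end{equation}
Since $a$ decays at infinity and belongs to $L^p_{loc}$ for some $p>3$, Rellich's compactness theorem gives
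\begin{equation}\label{weak}
f_n\rightharpoonup f\text{ in }H^1\quad\Longrightarrow\quad F(f_n)\to F(f)\text{ in }L^{6/5}.
\end{equation}

\subsection{Strichartz and propagation estimates}

We use the Strichartz estimates, including the endpoint $L^2_tL^6_x$ \cite{KT}. Fix a finite $q>6/(1-\gamma)$ and let $\mathcal Y=L^4_t(L^6_x\cap L^q_x)$. Since $\||x|^{-\gamma/2}f\|_{L^6}\lesssim\|f\|_{L^6\cap L^q}$, on any time interval we have
\begin{equation}\label{str}
\|F(u)\|_{L^2_tW^{1,6/5}_x}\lesssim\|u\|_{\mathcal Y}^2\|u\|_{L^\infty_tH^1_x}.
\end{equation}
This estimate yields local well-posedness in $C_tH^1\cap L^4_tW^{1,3}$ in the usual way. Solutions to the Cauchy problem \eqref{INLS} are taken in this class on compact time intervals.

Let $P^\pm$ be the spectral projections of $\frac1{2i}(x\cdot\nabla+\nabla\cdot x)$ onto the positive and negative half-lines, so that $P^++P^-=I$. Perry's estimate \cite{P} states that, for some $\delta_0>0$ and every $K$,
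\begin{equation}\label{perry}
\big\|\mathbf 1_{\{|x|\leq\delta_0s\}}e^{\pm is\Delta}\Pi_1P^\pm\big\|_{L^2\to L^2}\lesssim_K\langle s\rangle^{-K},\qquad s\geq0.
\end{equation}
By duality, scaling and density, $P^-e^{it\Delta}f\to0$ in $L^2$ as $t\to+\infty$, for each $f\in L^2$.

\begin{lem}\label{outgoing}
For $H\in L^\infty_s(\mathcal X\cap L^{6/5})$ and $0\leq T\leq T'$,
\[
\Big\|\int_T^{T'}P^\pm e^{\mp is\Delta}\nabla\Pi_NH(s)\,ds\Big\|_{L^2}\lesssim N^{\gamma-1}\langle N^2T\rangle^{\frac12-\gamma}\|H\|_{L^\infty_s\mathcal X}.
\]
\end{lem}

\begin{proof}
By scaling, take $N=1$. Let $\|f\|_{L^2}=1$ and $g(s)=e^{\pm is\Delta}\Pi_1P^\pm f$. Split $H$ with a smooth cutoff to the unit ball, and integrate by parts in the outer piece. This gives
\[
|\langle H(s),\partial_jg(s)\rangle|\lesssim\|H(s)\|_{\mathcal X}\Big(\|\nabla g(s)\|_{L^6(|x|\leq1)}+\|\langle x\rangle^{-\gamma}g(s)\|_{L^6}\Big).
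\]
All derivatives of $g$ are uniformly bounded. By \eqref{perry} and interpolation, the last factor is therefore $\lesssim\langle s\rangle^{-2}+\langle s\rangle^{-\gamma}\|g(s)\|_{L^6}$. We conclude by Cauchy-Schwarz and the endpoint Strichartz estimate.
\end{proof}

\subsection{Functions of complex time}

Fix $\delta>0$. Let $\cA$ be the ring of holomorphic functions on $\{|\Im t|<\delta\}$ which are bounded on each smaller strip, and define $\cA(H^2)$ in the same way for $H^2$-valued functions. Estimates for such functions are understood to be uniform on each smaller strip. We write $\tilde y(t)=\overline{y(\bar t)}$.

Let $\cR\subset\cA$ consist of the functions which extend boundedly and holomorphically to $\CC_+$. Equivalently, $y\in\cA$ belongs to $\cR$ if $\varphi(i\partial_t)y=0$ for all $\varphi\in C_c^\infty(0,\infty)$. Both rings are stable under differentiation. Let $\cK$ be the field of fractions of $\cR$.

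For $y\in\cK$ and $t_0\in\CC_+$, let $\ord_{t_0}y$ be the order of vanishing at $t_0$, negative at a pole. By the canonical factorization \cite[Chapter II]{G}, a nonzero $y\in\cR$ is the product of $e^{i\omega t}$ with $\omega\geq0$, a Blaschke product and an outer function. There is no other singular factor, since $y$ is holomorphic across $\R$. We set $\ord_\infty y=\omega$, and extend $\ord_\infty$ to quotients.

Each $\ord_{t_0}$, $t_0\in\CC_+\cup\{\infty\}$, is a valuation on $\cK$ which is non-negative on $\cR$. Its \textit{residue field} $\{\ord_{t_0}\geq0\}/\{\ord_{t_0}>0\}$ contains $\CC$. The order of a vector is the least order of its coordinates. We have
\begin{equation}\label{ordder}
\ord_{t_0}y'\geq\ord_{t_0}y-1\quad(t_0\in\CC_+),\qquad\ord_\infty y'\geq\ord_\infty y.
\end{equation}
The second inequality follows by differentiating $e^{-i\omega t}y\in\cR$ and using the quotient rule.

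\begin{lem}\label{liouville}
Let $y\in\cA$. If $y$ and $\tilde y$ belong to $\cK$ and have non-negative order at every point of $\CC_+\cup\{\infty\}$, then $y$ is constant.
\end{lem}

\begin{proof}
If $y\neq0$, it is an inner function times a quotient of outer functions. Being bounded on $\R$, it is bounded on $\CC_+$. The same holds for $\tilde y$, so $y$ extends to a bounded entire function.
\end{proof}

Analyticity in time also yields strong unique continuation in space.

\begin{lem}\label{ucp}
Let $O\subset\R^3$ be open and connected, and let $Z\in\cA(H^2)$ satisfy
\[
|(i\partial_t+\Delta)Z|\lesssim|x|^{-\gamma}(|Z|+|\tilde Z|)\quad\text{for }x\in O.
\]
If $Z$ vanishes to infinite order at some $x_0\in O$, then $Z=0$ in $O$.
\end{lem}

\begin{proof}
Put $r=|x-x_0|$ and $\|f\|_\sigma=\|r^{-\sigma-3/2}f\|_{L^2}$. For $\sigma\in\mathbb N+\frac12$ and $\|f\|_\sigma<\infty$,
\[
\sigma\|f\|_\sigma\leq2\|\Delta f\|_{\sigma-2}.
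\]
Indeed, on spherical harmonics of degree $l$, the Mellin transform turns $r^2\Delta$ into multiplication by $(\sigma+i\xi-l)(\sigma+i\xi+l+1)$, whose modulus is at least $\sigma/2$.

Take $\rho\leq1$ such that $B(x_0,3\rho)$ lies in $O$, and avoids the origin if $x_0\neq0$. Let $\chi\in C_c^\infty(B(x_0,2\rho))$ equal $1$ on $B(x_0,\rho)$. For $0\leq y\leq\delta/2$, the quantity $M(\sigma,y)=\sup_{|\Im t|\leq y}\|\chi Z(t)\|_\sigma$ is finite. Cauchy's estimate gives, for $y+h\leq\delta/2$,
\[
\sigma M(\sigma,y)\leq\frac2hM(\sigma-2,y+h)+CM(\sigma,y)+C\rho^{-\sigma}.
\]
Fix $\sigma_0\geq2C$ in $\mathbb N+\frac12$. Given $n$, set $h=\delta/(2n)$ and $M_j=M(\sigma_0+2j,(n-j)h)$. Then
\[
M_j\leq\frac{4n}{\delta j}M_{j-1}+\rho^{-\sigma_0-2n}\quad(1\leq j\leq n),\qquad\text{so}\qquad M_n\leq e^{4n/\delta}\big(M_0+\rho^{-\sigma_0-2n}\big).
\]
Here $M_0$ does not depend on $n$. Letting $n\to\infty$, we obtain $Z=0$ for $r<\rho e^{-2/\delta}$, first for real $t$ and then on the whole strip. A chain of balls in $O\setminus\{0\}$ completes the proof.
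\end{proof}

\section{Formal solutions at the vertex}

Write $x=r\theta$ with $\theta\in S^2$, and set
\[
\beta=2-b,\qquad A(\theta)=\mu(\theta_3-c)_+^\lambda,\qquad\Sigma=\{\theta\in S^2:\theta_3<c\}.
\]
Let $\mathcal H_l$ be the space of spherical harmonics of degree $l$, with a basis of polynomials with rational coefficients. Let $\pi_l$ be the orthogonal projection onto $\mathcal H_l$.

\subsection{The formal expansion}

Let $D=i\partial_t$. For a formal series $f=\sum_{n\geq0}f_nr^n$, define
\begin{equation}\label{JN}
\begin{aligned}
\cJ_l&=\sum_{s\geq0}\frac{(-D)^s\,r^{l+2s}}{2^ss!\,(2l+3)(2l+5)\cdots(2l+2s+1)},\\
\cN_lf&=\sum_{0\leq s\leq l/2}\frac{D^sf_{l-2s}}{2^ss!\,(2l-1)(2l-3)\cdots(2l-2s+1)}.
\end{aligned}
\end{equation}
We will use Neumann's expansion in spherical Bessel functions, which here reads
\begin{equation}\label{neumann}
f=\sum_{l\geq0}\cJ_l\,\cN_lf.
\end{equation}
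To check it, treat $D$ as a scalar. Then $\cJ_l$ solves $(r^2y')'=(l(l+1)-Dr^2)y$, and $\cN_lf$ is the residue of $y_lf$, where $y_l=r^{-l-1}(1+O(r^2))$ is the solution of the opposite parity. For $l\neq l'$, the product $y_l\cJ_{l'}$ is a multiple of $\big(r^2(y_l\cJ_{l'}'-y_l'\cJ_{l'})\big)'$, so it has no residue. Thus $\cN_l\cJ_{l'}=\delta_{ll'}$, and \eqref{neumann} follows by triangularity.

Let $h_l(t),\tilde h_l(t)\in\mathcal H_l$ be given for $l\geq0$. In this section, quantities with and without a tilde are \textit{independent}. Define functions $U_{k,n}(t,\theta)$, equal to zero for $n<0$, by $\sum_nr^nU_{0,n}=\sum_l\cJ_lh_l$ and, for $k\geq1$,
\begin{equation}\label{rec}
\big(\Delta_{S^2}+\nu(\nu+1)\big)U_{k,n}=-DU_{k,n-2}-A\sum U_{k_1,n_1}U_{k_2,n_2}\tilde U_{k_3,n_3},\qquad\nu=k\beta+n.
\end{equation}
The sum runs over $k_1+k_2+k_3=k-1$ and $n_1+n_2+n_3=n$. The $\tilde U_{k,n}$ are defined by exchanging quantities with and without a tilde and replacing $D$ by $-D$. These relations say that $U=\sum r^{k\beta+n}U_{k,n}$ formally solves $(D+\Delta)U+r^{-b}AU^2\tilde U=0$.

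The operator on the left of \eqref{rec} is invertible on $C(S^2)$ for $\nu\notin\mathbb Z$. Hence $U_{k,n}(\theta)$ is a polynomial in the coordinates of the $D^sh_l$ and $D^s\tilde h_l$. Its coefficients are meromorphic in $\beta\in\CC$, with poles only at rational points. By induction, we have the following property.
\begin{itemize}
\item[(W)] Each monomial of $U_{k,n}$ has $k+1$ factors of type $D^sh_l$ and $k$ factors of type $D^s\tilde h_l$. The weights $l+2s$ of its factors add up to $n$.
\end{itemize}

The next choice of data models the leading behavior at a point of $\CC_+\cup\{\infty\}$. Fix integers $m\geq0$ and $d\geq1$. Replace $D$ by $i\epsilon\partial_t$, with $\epsilon\in\CC$. Take $h_l=\tilde h_l=0$ for $l<m$, and
\begin{equation}\label{data}
h_{m+j}=X_j\,t^{d-j/2},\qquad\tilde h_{m+j}=Y_j\,t^{-d-j/2},\qquad X_j,Y_j\in\mathcal H_{m+j},\quad j\geq0.
\end{equation}
Then $U_{k,(2k+1)m+j}=\cU_{k,j}\,t^{d-j/2}$, where $\cU_{k,j}(\theta)$ is a polynomial in $(X,Y,\epsilon)$. It is homogeneous of degree $k+1$ in $X$ and of degree $k$ in $Y$. It is also homogeneous of weight $j$, when $X_s,Y_s$ have weight $s$ and $\epsilon$ has weight $2$. In particular,
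\[
\cU_{1,j}=L_j(X_0)Y_j+(\text{terms involving no }Y_s\text{ with }s\geq j),
\]
where the linear map $L_j(X_0)$ depends quadratically on $X_0$. Consider the following systems, in which each equation is required to hold for all $\theta\in\Sigma$.
\begin{itemize}
\item[(S1)] $L_j(X_0)Y_j=0$, with $X_0\neq0$ and $Y_j\neq0$.
\item[(S2)] $\cU_{k,0}=0$ for all $k\geq k_0$, with $X_0\neq0$ and $Y_0\neq0$.
\item[(S3)] $\cU_{k,j}=0$ for all $k\geq0$ and $2d<j\leq J$, with $X_0\neq0$, $Y_0\neq0$ and $\big(\epsilon,(X_j,Y_j)_{1\leq j\leq J}\big)\neq0$.
\end{itemize}

\begin{pro}\label{algebra}
Let $c,\lambda$ be as in Theorem \ref{rigidity}. There are integers $J_0(m,d)>2d$ and a countable set $\mathcal B\supset\Q$ with the following property. For $b\in(0,1)\setminus\mathcal B$, all $m,j,k_0\geq0$, $d\geq1$ and $J\geq J_0(m,d)$, none of the systems \textup{(S1)--(S3)} has a solution over any field containing $\CC$.
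\end{pro}

By Hilbert's basis theorem and the Nullstellensatz, it suffices to exclude complex solutions. We do so in a limiting case, reached by sending first $\beta\to0$ and then $\lambda\to-1$. These limits are taken in the polynomial systems only.

\subsection{Reduction to a circle}\label{reduction}

We use the following principle of elimination theory. Suppose that a system with the homogeneities and side conditions of (S1), (S2) or (S3) has no solution. Then finitely many of its equations already have none. Let their coefficients vary, keeping the homogeneities. The coefficient vectors which admit a solution form a constructible set defined over $\Q$, by Chevalley's theorem. This set is closed in the usual topology, because solutions can be normalized to lie in a compact set. It is therefore Zariski closed. Consequently, \textit{there is a polynomial over $\Q$ in finitely many coefficients of the system, nonzero for the given system, whose non-vanishing excludes solutions.}

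We now compute the limit $\beta\to0$. Iterating \eqref{rec} in $n$ produces products of the resolvents $(\Delta_{S^2}+\nu(\nu+1))^{-1}$ at $\nu=k\beta+n'$, for $n'=n,n-2,\dots$. At $\beta=0$, the resolvent with index $n'$ has polar part $\pi_{n'}/(k\beta(2n'+1))$. On $\mathcal H_l$, $l\neq n'$, it takes the value $1/((n'-l)(n'+l+1))$. The projections are mutually orthogonal, so each product has at most a simple pole. By induction, the limits
\[
\Psi_k=\lim_{\beta\to0}\Big(\frac{-4\pi\beta}{\int_{S^2}A}\Big)^k\sum_nr^nU_{k,n}
\]
exist coefficientwise, and so do the analogous $\tilde\Psi_k$. For $n'=l\pm2s$ we have $(n'-l)(n'+l+1)=\pm2s(2l+1\pm2s)$. Comparing with \eqref{JN}, we find
\begin{equation}\label{limit}
k\Psi_k=\sum_{l\geq0}\cJ_lB_l\,\cN_lG_{k-1},\qquad G_k=\sum_{k_1+k_2+k_3=k}\Psi_{k_1}\Psi_{k_2}\tilde\Psi_{k_3},
\end{equation}
and likewise with tildes. Here
\[
B_lf(\theta)=\int P_l(\theta\cdot\theta')f(\theta')\,d\mathfrak m_\lambda(\theta'),
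\]
$P_l$ is the Legendre polynomial, and $\mathfrak m_\lambda$ is the probability measure proportional to $A\,d\theta$. The coefficients of $\Psi_k$ are polynomials in $\theta$, so they vanish on $\Sigma$ only if they vanish on $S^2$.

The relations \eqref{limit} depend on $\mathfrak m_\lambda$ only through the moments
\[
\int\theta_3^n\,d\mathfrak m_\lambda=c^n+\sum_{s=1}^n\binom nsc^{n-s}(1-c)^s\frac{\lambda+1}{\lambda+1+s}.
\]
Thus, in our bases, the limit systems have coefficients which are rational in $\lambda$ over $\Q(i,c)$ and regular at $\lambda=-1$. At that value we get the moments of the uniform probability measure $\mathfrak m_{-1}$ on the circle $\{\theta_3=c\}$.

Suppose that one of the systems has no solution for $\beta=0$ and $\mathfrak m_{-1}$. Since $\lambda$ is transcendental over $\Q(i,c)$, the principle above shows that it has none for $\beta=0$ and $\mathfrak m_\lambda$. A second application gives a meromorphic function of $\beta$, nonzero at $\beta=0$, outside whose zeros and poles there is no solution. The normalized coefficients do not depend on $\mu$, and there are countably many systems. Hence it suffices to prove that (S1)--(S3) have no solution for \eqref{limit} with the measure $\mathfrak m_{-1}$.

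Parametrize the circle by the azimuthal variable $z$, $|z|=1$. Let $\mathcal O$ be the ring of formal series $\sum_{|q|\leq n}f_{n,q}z^qr^n$, which is an integral domain. At $t=1$, the restrictions $\psi_k,g_k$ of $\Psi_k,G_k$ to the circle belong to $\mathcal O$. By the addition theorem, $B_l$ followed by restriction is the operator $\sigma_l$ which multiplies $z^q$, $|q|\leq l$, by
\begin{equation}\label{sigma}
\sigma_{l,q}=\frac{(l-|q|)!}{(l+|q|)!}P_l^{|q|}(c)^2=\frac{(-1)^q}{4^l}\binom{2l}{l}\binom{2l}{l+q}c^{2l}+(\text{lower powers of }c)\ \in\Q[c].
\end{equation}
Since $c$ is transcendental, $\sigma_{l,q}\neq0$, and restriction to the circle is injective on each $\mathcal H_l$. Equation \eqref{limit} gives
\begin{equation}\label{circle}
k\psi_k=Sg_{k-1},\qquad k\tilde\psi_k=\tilde S\tilde g_{k-1},\qquad S=\sum_l\cJ_l\,\sigma_l\,\cN_l,
\end{equation}
where $\tilde S$ has $-D$ in place of $D$. If $\epsilon=0$, both operators just apply $\sigma_n$ to the coefficient of $r^n$.

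\subsection{An arithmetic lemma}

Below, \textit{polynomial} and \textit{rational} refer to the variable $r$, over the field $\CC(z)$, at $t=1$. The degree of a rational function is its order of growth as $r\to\infty$. The key fact is that $\tilde S$ destroys rationality. The reason is that every prime in $(n,2n]$ divides $\binom{2n}{n}$.

\begin{lem}\label{arith}
Let $R=\sum_{n\geq n_0}R_n(z)r^nt^{-\alpha_n}$, where $\alpha_n=d+(n-n_0)/2$, and assume that $R|_{t=1}\in\mathcal O\setminus\{0\}$. If $R$ and $\tilde SR$ are rational, then $\epsilon=0$ and $R$ is a polynomial.
\end{lem}

\begin{proof}
Assume the contrary. Put $\varepsilon=i\epsilon$ and $(\alpha)_s=\alpha(\alpha+1)\cdots(\alpha+s-1)$, and let $W_n$ be the coefficients of $\tilde SR$. By \eqref{JN} and \eqref{neumann},
\begin{gather}
V_n:=\sum_{s}\frac{\varepsilon^s(\alpha_{n-2s})_s\,R_{n-2s}}{2^ss!\,(2n-1)(2n-3)\cdots(2n-2s+1)},\label{V}\\
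R_n=\sum_{l+2s=n}\tau_{l,s}V_l,\qquad W_n=\sum_{l+2s=n}\tau_{l,s}\,\sigma_lV_l,\qquad\tau_{l,s}=\frac{(-\varepsilon/4)^s(\alpha_l)_s}{s!\,(l+\frac32)_s}.\label{RW}
\end{gather}
Rationality means that $(R_n)$ and $(W_n)$ satisfy linear recurrences over $\CC(z)$ for large $n$.

\textbf{Step 1. Extracting the leading power of $c$.}
As $c$ is transcendental, there is a non-archimedean absolute value $|\cdot|_*$ on $\CC$ which is trivial on $\Q$ and has $|c|_*>1$. Its value group is divisible, and its residue field $\Bbbk$ has characteristic zero. Extend it to $\CC(z)$ by the Gauss norm, and then to an algebraic closure. The value group does not change. In this proof, a bar denotes the residue class.

For large $n$, $R_n$ is a finite sum of terms $p_\iota(n)\rho_\iota^n$, with nonzero polynomials $p_\iota$ and distinct $\rho_\iota\neq0$. Our assumptions are invariant under $(R_n,\varepsilon)\mapsto(C\kappa^nR_n,\kappa^2\varepsilon)$, for $C,\kappa\in\CC\setminus\{0\}$. We may therefore assume that the largest of the numbers $|\varepsilon|_*^{1/2}$ and $|\rho_\iota|_*$ equals $1$.

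If $|\varepsilon|_*=1$, the recurrence shows that $\sup_n|R_n|_*$ is attained, and we normalize it to $1$. If $|\varepsilon|_*<1$, the terms with $|\rho_\iota|_*<1$ tend to zero. The sum of the other terms satisfies a recurrence whose coefficients have size at most $1$, the first and the last having size $1$. Its maximal size on a block of indices as long as the order of this recurrence is thus constant, and we normalize it to $1$. Then $\bar R_n$ is defined for large $n$ and is nonzero infinitely often, and \eqref{V} gives $\bar V_n=\bar R_n$ for large $n$. In this case we set the finitely many undefined $\bar R_n$ equal to zero.

In both cases $(V_n)$ is bounded, and $|V_n|_*\leq1$ for large $n$. By \eqref{sigma} and \eqref{RW}, for large $n$ the residue class of $c^{-2n}W_n$ is
\begin{equation}\label{T}
T_n=\frac1{4^n}\binom{2n}n\sum_{|q|\leq n}(-1)^q\binom{2n}{n+q}\bar V_{n,q}z^q.
\end{equation}
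Reducing suitably normalized recurrences, we see that $(\bar R_n)$ and $(T_n)$ satisfy non-trivial linear recurrences over $\Bbbk[z]$ for large $n$. Write the second one as $\sum_{s=0}^{K}Q_sT_{n+s}=0$, with $Q_0\neq0$.

\textbf{Step 2. Reduction modulo a prime.}
We claim that $T_n=0$ for large $n$. Suppose that $T_{n_1}\neq0$, where $n_1$ is so large that the preceding relations hold for $n\geq n_1$. Let $\Lambda\subset\Bbbk$ be a finitely generated ring containing $\bar\varepsilon$, the initial values of $(\bar R_n)$ coefficientwise, and all nonzero coefficients of the two recurrences and of $T_{n_1}$, together with their inverses. By polynomial division, every $\bar R_n$ belongs to $\Lambda[z,z^{-1}]$. By Noether normalization, for every sufficiently large prime $p$ there is a homomorphism from $\Lambda$ to a field of characteristic $p$. It extends to the ring $\Lambda_p$ obtained by inverting the integers prime to $p$.

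In \eqref{V}, only terms with $n-2s\geq|q|$ contribute to the coefficient of $z^q$. For these terms, the numbers $2n-1,\dots,2n-2s+1$ are among the factors in the numerator of
\[
\binom{2n}{n+q}=\frac{2n(2n-1)\cdots(n+|q|+1)}{(n-|q|)!}.
\]
It follows that $T_n\in\binom{2n}n\Lambda_p[z,z^{-1}]$ for $n_1\leq n<p$. Hence the image of $T_n$ in characteristic $p$ vanishes for $p/2<n<p$. For large $p$, running the recurrence backwards shows that the image of $T_{n_1}$ vanishes as well. This contradicts the choice of $\Lambda$, and proves the claim.

\textbf{Step 3. Conclusion.}
By \eqref{T}, $\bar V_n=0$ for large $n$. If $|\varepsilon|_*<1$, this contradicts Step 1. Let $|\varepsilon|_*=1$. Then $\bar R=\sum\bar R_nr^n$ is nonzero and rational, and it is given by the reduction of \eqref{RW}, with finitely many values of $l$. Embed in $\CC$ a finitely generated field containing all the quantities involved. Since $|\bar\tau_{l,s}|\leq C_l^{s+1}/s!$, the series $\bar R$ becomes an entire function. Being rational, it is a polynomial.

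Choose a parity for which some $\bar V_l\neq0$. Let $l_0$ and $l_1$ be the least and the greatest such $l$ of this parity. We have $(\alpha_l)_s=\Gamma(\alpha_{l+2s})/\Gamma(\alpha_l)$ and $\alpha_l>0$. So \eqref{RW} gives, for all large $n$ of this parity,
\[
\sum_{l}C_l'\,\bar V_l\,\frac{\Gamma(\frac{n-l_0}2+1)\,\Gamma(\frac{n+l_1+3}2)}{\Gamma(\frac{n-l}2+1)\,\Gamma(\frac{n+l+3}2)}=0,
\]
where $l$ runs over this parity and the $C_l'$ are nonzero constants. The left side is a polynomial in $n$, so it vanishes identically. At $n=l_0$, however, the term $l=l_0$ is nonzero and all the others vanish. This is a contradiction.
\end{proof}

\begin{lem}\label{homog}
Let $\epsilon=0$, and let $n_1\geq0$ and $n_2$ be integers with $\varrho=n_1+n_2\geq1$. Let $\psi_k\in\CC(z)r^{n_1+k\varrho}$ and $\tilde\psi_k\in\CC(z)r^{n_2+k\varrho}$, with $\psi_0\tilde\psi_0\neq0$. Suppose that the associated cubic sums $g_k,\tilde g_k$ belong to $\mathcal O$ and that \eqref{circle} holds. Then $\psi_k\neq0$ for infinitely many $k$.
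\end{lem}

\begin{proof}
Otherwise $\psi=\sum\psi_k$ is a polynomial. Put $\tilde\psi=\sum\tilde\psi_k$. By \eqref{circle}, $g=\psi^2\tilde\psi$ is a polynomial with $\deg g=\deg\psi\geq1$. Hence $\tilde\psi=g/\psi^2$ and $\tilde g=\tilde\psi^2\psi=g^2/\psi^3$ are rational. So is
\[
\tilde S\tilde g=\sum_kk\tilde\psi_k=\varrho^{-1}(r\partial_r-n_2)\tilde\psi.
\]
By Lemma \ref{arith}, in which the powers of $t$ play no role when $\epsilon=0$, $\tilde g$ is a nonzero polynomial. But $\deg\tilde g=-\deg\psi<0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{algebra}]
By Section \ref{reduction}, we may work with \eqref{limit} and the measure $\mathfrak m_{-1}$.

The restriction of $L_j(X_0)Y_j$ to the circle is $\sigma_{3m+j}(X_0^2Y_j)\neq0$. So (S1) has no solution. For (S2), take $\epsilon=0$ and $X_j=Y_j=0$ for $j\geq1$. If $m\geq1$, Lemma \ref{homog} applies. If $m=0$, then $\psi_k$ is a positive multiple of $X_0^{k+1}Y_0^k$. So (S2) has no solution either.

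Next, suppose that (S3) has a solution with $J=\infty$. Then each $\Psi_k$ is a polynomial in $r$, and
\begin{equation}\label{degree}
\deg\Psi_k\leq(2k+1)m+2d.
\end{equation}
The terms of the first sum in \eqref{limit} take values in different spaces $\mathcal H_l$. Hence each of them is a polynomial, and only finitely many are nonzero. Restricting them to the circle, inverting $\sigma_l$ and using \eqref{neumann}, we see that every $g_k$ is a polynomial.

Now $g_k$ equals $\psi_0^2\tilde\psi_k$ plus terms involving $\tilde\psi_{k'}$ only for $k'<k$. By induction, all $\tilde\psi_k$ are rational, and hence so are all $\tilde g_k$. Since $\tilde S\tilde g_k=(k+1)\tilde\psi_{k+1}$ and $\tilde g_0\neq0$, Lemma \ref{arith} shows that $\epsilon=0$ and that every $\tilde g_k$ is a polynomial.

Set $n_1=\deg\psi_0\geq m$, $n_2=\deg\tilde\psi_0$ and $\varrho=n_1+n_2$. By induction in \eqref{circle},
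\[
\deg\psi_k\leq n_1+k\varrho,\qquad\deg\tilde\psi_k\leq n_2+k\varrho.
\]
The terms of exactly these degrees, in the expansions at $r=\infty$, again satisfy \eqref{circle}. Their cubic sums are homogeneous parts of the polynomials $g_k,\tilde g_k$, so they belong to $\mathcal O$. If $\varrho>2m$, then \eqref{degree} contradicts Lemma \ref{homog}. Thus $\varrho\leq2m$.

On the other hand, $\tilde g_0=\psi_0\tilde\psi_0^2$ is a polynomial whose lowest term has degree $3m$. Therefore
\[
3m\leq\deg\tilde g_0=2\varrho-n_1\leq4m-n_1\leq3m.
\]
So $\psi_0$ and $\tilde g_0$ are homogeneous in $r$, and then so is $\tilde\psi_0$. This means that $X_j=Y_j=0$ for all $j\geq1$. Together with $\epsilon=0$, it contradicts the side condition in (S3).

Finally, suppose that (S3) has solutions for arbitrarily large finite $J$. Normalize $|X_0|=|Y_0|=1$. For $2d<j\leq J$, the equation with $k=0$ gives $X_j=0$. The one with $k=1$ determines $Y_j$ from the unknowns of lower weight, because $L_j(X_0)$ is injective, uniformly for $|X_0|=1$. In particular, the vector $\big(\epsilon,(X_j,Y_j)_{1\leq j\leq2d}\big)$ is nonzero, and by weighted scaling we give it norm $1$. Then each $Y_j$ is bounded independently of $J$. A diagonal subsequence converges to a solution with $J=\infty$, which is impossible. This gives $J_0(m,d)$ and ends the proof.
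\end{proof}

\section{Proof of the rigidity theorem}

In this section, $\mathcal B$ is the set given by Proposition \ref{algebra}, $b\notin\mathcal B$, and $w$ is a non-radiative solution. We first show that $w$ is analytic in time, in the spirit of the regularity theory for attractors of Hale and Raugel \cite{HR}.

\begin{lem}\label{analytic}
For some $\delta>0$, we have $w\in\cA(H^2)$.
\end{lem}

\begin{proof}
Let $Z$ be non-radiative, with $(i\partial_t+\Delta)Z=-H$ and $H\in L^\infty_t(\mathcal X\cap L^{6/5})$. By Duhamel's formula,
\[
Z(t)=-i\int_0^\infty e^{-is\Delta}H(t+s)\,ds=i\int_0^\infty e^{is\Delta}H(t-s)\,ds
\]
as weak limits. Use the first expression for $P^+\nabla\Pi_NZ$ and the second for $P^-\nabla\Pi_NZ$. By Lemma \ref{outgoing},
\begin{equation}\label{high}
\|\Pi_{>N}Z\|_{L^\infty_tH^1}\lesssim N^{\gamma-1}\|H\|_{L^\infty_t\mathcal X},\qquad N\geq1.
\end{equation}

Let $x_n=\|\partial_t^nw\|_{L^\infty_tH^1}/n!$, and fix $\kappa>0$ with $3\kappa x_0^2\leq\frac12$. We estimate the high frequencies of $\partial_t^nw$ by \eqref{high}, with $N$ large. For the low frequencies we use the identity $\partial_t^nw=i\partial_t^{n-1}(\Delta w+F(w))$. By \eqref{tri}, for $n\geq1$,
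\[
x_n\leq\kappa\sum_{n_1+n_2+n_3=n}x_{n_1}x_{n_2}x_{n_3}+C\Big(x_{n-1}+\sum_{n_1+n_2+n_3=n-1}x_{n_1}x_{n_2}x_{n_3}\Big).
\]
This is justified by induction on $n$. The same estimate, applied to difference quotients of $\partial_t^{n-1}w$, shows that $x_n$ is finite. The identity above and the $L^1$ bound in \eqref{tri} then show that $\partial_t^nw$ is non-radiative.

By the implicit function theorem, the equation $\xi=x_0+\kappa(\xi^3-x_0^3)+Cs(\xi+\xi^3)$ has an analytic solution $\xi(s)$ with $\xi(0)=x_0$. Its Taylor coefficients majorize the $x_n$. Hence $w$ extends to a bounded holomorphic $H^1$-valued function on a strip, and there
\[
\Delta w=-i\partial_tw-aw^2\tilde w.
\]
Fix $\gamma'\in(\gamma,1)$. If $w,\tilde w\in L^2\cap L^p$ with $p\geq6$, the right side is in $L^2+L^{p_1}$, where $1/p_1=3/p+\gamma'/3$. Elliptic regularity then either gives $w\in L^\infty$ or lowers $1/p$ by at least $(1-\gamma')/4$. After finitely many steps $w$ is bounded. Since $a\in L^2+L^\infty$, it follows that $w\in\cA(H^2)$.
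\end{proof}

Next we show that the radiating frequencies are absent outside the medium.

\begin{lem}\label{onesided}
For $\theta\in\Sigma$ and small $r>0$, we have $w(\cdot,r\theta)\in\cR$.
\end{lem}

\begin{proof}
Fix $\varphi\in C_c^\infty(0,\infty)$ and let $Z=\varphi(i\partial_t)w$. This is a convolution in time, so $Z$ is non-radiative and belongs to $\cA(H^2)$. By (A2) and (A3), the points $r\theta$ and the half-space $\{x_3<-L\}$ lie in the same component of the complement of $\operatorname{supp}a$. By Lemma \ref{ucp}, it suffices to show that $Z=0$ for $x_3<-L-1$.

After a translation, $F=F(w)\in L^\infty_tL^1_x$ is supported in the cone $K=\{x_3\geq\eta|x'|\}$. Since $w$ is non-radiative, for every Schwartz function $f$ we have
\begin{equation}\label{orth}
\int_\R\langle F(t),e^{it\Delta}f\rangle\,dt=0.
\end{equation}
The integral converges absolutely in $(t,x)$, by the dispersive estimate.

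\textbf{Step 1. Evanescent waves.}
Let $\zeta=(\cos\vartheta\cos\alpha,\cos\vartheta\sin\alpha,\sin\vartheta)$. For $g\in C_c^\infty((0,\infty)\times\R/2\pi\mathbb Z)$, set
\[
I(\vartheta)=\iint F(t,x)\Big(\iint g(k,\alpha)\,e^{ik^2t+ik\zeta\cdot x}\,dk\,d\alpha\Big)dx\,dt.
\]
If $|\Re\vartheta|$ is small and $\Im\vartheta>0$, then $\Im\zeta\cdot x\gtrsim|x|\Im\vartheta$ on $K$. Integrating by parts twice in the variable $k^2$, we see that $I$ is holomorphic in this half-strip, and that $|I(\vartheta)|\lesssim(\Im\vartheta)^{-2}$ for $\Im\vartheta\leq1$.

The same bound holds, uniformly in $T$, for the entire functions $I_T$ obtained by truncating $F$ to $|t|+|x|<T$. They converge to $I$ locally uniformly in the half-strip. By the uniform bound, their boundary values converge to that of $I$ as distributions on the real segment. Testing $I_T$ against a smooth function of real $\vartheta$ gives a truncation of \eqref{orth}. So $I$ has boundary value zero, and hence $I\equiv0$ (see \cite[Section 3.1]{H}).

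Take $\vartheta$ purely imaginary. The exponential becomes $e^{i\tau t+i\xi'\cdot x'-\kappa x_3}$, where $\tau=k^2<|\xi'|^2$ and $\kappa=(|\xi'|^2-\tau)^{1/2}$. Given $g_1\in C_c^\infty(\{0<\tau<|\xi'|^2\})$ and $s<0$, let
\[
\Phi(t,x)=\iint\frac{g_1(\tau,\xi')}{2\kappa}\,e^{i\tau t+i\xi'\cdot x'-\kappa|x_3-s|}\,d\tau\,d\xi'.
\]
Superposing the identities $I=0$, we get $\iint F\Phi\,dx\,dt=0$. On the other hand,
\[
(-i\partial_t+\Delta)\Phi=-\delta_{x_3=s}\iint g_1(\tau,\xi')e^{i\tau t+i\xi'\cdot x'}\,d\tau\,d\xi'.
\]
Testing the equation against $\Phi$, we find that $w(\cdot,\cdot,s)$ has no frequencies $e^{-i\tau t-i\xi'\cdot x'}$ with $0<\tau<|\xi'|^2$.

\textbf{Step 2. Propagating waves.}
By Step 1, for $x_3<0$ the Fourier transform of $Z$ in $(t,x')$ is supported in a compact convex set $\{|\xi'|^2\leq\tau\leq\tau_1\}$. It solves $\partial_3^2\hat Z=-(\tau-|\xi'|^2)\hat Z$. Solve this equation for all $x_3\in\R$, with the same data at $x_3=-1$. On the convex set, all derivatives of the corresponding cosine and sine multipliers grow polynomially in $x_3$. By \cite[Theorem 2.3.10]{H}, we obtain a smooth, polynomially bounded solution $Z^\sharp$ to the free equation on $\R\times\R^3$, equal to $Z$ for $x_3\leq-1$.

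Let $\hat f\in C_c^\infty(\{\pm\xi_3>0\})$. As $t\to\mp\infty$, $e^{it\Delta}f$ decays faster than any power of $|t|+|x|$ on $\{x_3\geq-1\}$. Therefore
\[
\langle Z^\sharp(0),f\rangle=\langle Z^\sharp(t),e^{it\Delta}f\rangle=\langle Z(t),e^{it\Delta}f\rangle+o(1)\to0.
\]
So the Fourier transform of $Z^\sharp(0)$ is supported in $\{\xi_3=0\}$, and $Z^\sharp(0)$ is a polynomial in $x_3$. Since it is square integrable on a half-space, it vanishes. Hence $Z^\sharp=0$.
\end{proof}

We now connect $w$ to the formal solutions of Section 3. From here on, the tilde again means $\tilde y(t)=\overline{y(\bar t)}$.

\begin{lem}\label{expansion}
There are $\mathcal H_l$-valued functions $h_l$, with coordinates in $\cR$, such that for every $K\geq0$
\begin{equation}\label{exp}
w(t,r\theta)=\sum_{k\beta+n<K\beta}r^{k\beta+n}U_{k,n}(t,\theta)+O(r^{K\beta})\qquad\text{as }r\to0.
\end{equation}
Here the $U_{k,n}$ are formed from $(h_l,\tilde h_l)$ by \eqref{rec}. Moreover, $U_{k,n}(\cdot,\theta)\in\cR$ for $\theta\in\Sigma$.
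\end{lem}

\begin{proof}
We use a standard fact, which follows by subtracting a Taylor polynomial from the Newtonian kernel. Let $f$ be bounded near $0$, with $\Delta f=O(r^{\nu-2})$ for a non-integer $\nu>0$. Then $f$ is a harmonic polynomial of degree less than $\nu$ plus $O(r^\nu)$, with uniform bounds.

It suffices to prove \eqref{exp} for integer $K$. For $K=0$ it follows from Lemma \ref{analytic}. Assume it for $K$, with coefficients in $\cA$. By Cauchy's estimates, it can be differentiated in $t$. Insert it into the right side of $\Delta w=-i\partial_tw-aw^2\tilde w$. Since $\beta<2$, this expands $\Delta w$ up to $O(r^{(K+1)\beta-2})$.

As $\beta$ is irrational, the exponents $k\beta+n$ are distinct, and they are not integers when $k\geq1$. For $k\geq1$, each term is thus the Laplacian of a unique homogeneous function, given by \eqref{rec}. For $k=0$, it is the Laplacian of a homogeneous polynomial. Subtracting these functions from $w$ and using the fact above, we obtain \eqref{exp} for $K+1$. The new coefficients belong to $\cA$, being uniform limits of elements of $\cA$.

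The terms with $k=0$ form a power series in $x$ which solves the free equation. It therefore equals $\sum\cJ_lh_l$, with $h_l=\pi_lU_{0,l}$. Finally, let $\theta\in\Sigma$. Extracting the coefficients of \eqref{exp} one at a time as $r\to0$, Lemma \ref{onesided} gives $U_{k,n}(\cdot,\theta)\in\cR$. A polynomial on $S^2$ is determined by its values on $\Sigma$, so the coordinates of $h_l$ belong to $\cR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigidity}]
If all $h_l$ vanish identically, then $w=0$ by Lemmas \ref{expansion} and \ref{ucp}. Otherwise, let $m$ be the least index with $h_m\not\equiv0$, and write $U_k^j=U_{k,(2k+1)m+j}$. By Lemma \ref{expansion},
\begin{equation}\label{positive}
\ord_{t_0}U_k^j(\cdot,\theta)\geq0\qquad\text{for all }\theta\in\Sigma\text{ and }t_0\in\CC_+\cup\{\infty\}.
\end{equation}

\textbf{Step 1. Meromorphic continuation of the conjugates.}
By (W),
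\begin{equation}\label{triangular}
U_1^j=L_j(h_m)\tilde h_{m+j}+\big(\text{a polynomial in the }D^sh_l\text{ and in the }D^s\tilde h_l\text{ with }l<m+j\big).
\end{equation}
Choose a real $t_1$ with $h_m(t_1)\neq0$. Since (S1) has no solution, evaluating $L_j(h_m(t_1))$ at suitable points of $\Sigma$ gives an invertible square matrix. As a function of $t$, its determinant is a nonzero element of $\cR$. By Cramer's rule and induction on $j$, all coordinates of all $\tilde h_l$ belong to $\cK$.

\textbf{Step 2. The leading coefficient has constant modulus.}
Fix $t_0\in\CC_+\cup\{\infty\}$, and let $y_1,y_2$ be coordinates of $h_m,\tilde h_m$ of least order at $t_0$. Suppose that $\ord_{t_0}(y_1y_2)<0$. By \eqref{positive}, $U_k^0/(y_1^{k+1}y_2^k)$ has positive order for all $\theta\in\Sigma$ and all large $k$. The residue classes of $h_m/y_1$ and $\tilde h_m/y_2$ then solve (S2), which is impossible.

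Hence the product of any coordinate of $h_m$ with any coordinate of $\tilde h_m$ has non-negative order everywhere. By Lemma \ref{liouville}, all these products are constant. It follows that
\[
h_m(t)=f(t)h_m(0),\qquad f\in\cR,\qquad f\tilde f=1,\qquad f(0)=1.
\]

\textbf{Step 3. The function $f$ has no zeros.}
Suppose that $d=\ord_{t_0}f\geq1$ for some $t_0\in\CC_+$, and take $J=J_0(m,d)$. Let $\kappa$ be the least number in $[\frac12,\infty)$ such that
\[
\ord_{t_0}h_{m+j}\geq d-\kappa j,\qquad\ord_{t_0}\tilde h_{m+j}\geq-d-\kappa j,\qquad0\leq j\leq J.
\]
Letting $t-t_0\to0^+$, define
\[
X_j=\lim\,(t-t_0)^{\kappa j-d}h_{m+j}(t),\qquad Y_j=\lim\,(t-t_0)^{\kappa j+d}\tilde h_{m+j}(t).
\]
Set $\epsilon=1$ if $\kappa=\frac12$, and $\epsilon=0$ otherwise. A time derivative has weight $2$ and lowers the order by at most $1$. So it acts on the leading terms as in \eqref{data} when $\kappa=\frac12$, and it is negligible when $\kappa>\frac12$. By (W),
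\[
\lim\,(t-t_0)^{\kappa j-d}\,U_k^j=\cU_{k,j}(X,Y,\epsilon),\qquad j\leq J.
\]
For $j>2d$, this vanishes on $\Sigma$ by \eqref{positive}. Also $X_0,Y_0\neq0$. If $\epsilon=0$, the minimality of $\kappa$ gives $(X_j,Y_j)\neq0$ for some $j\geq1$. We have found a solution to (S3), a contradiction.

Let $\omega=\ord_\infty f\geq0$. Lemma \ref{liouville}, applied to $e^{-i\omega t}f$, gives $f=e^{i\omega t}$. Then $L_j(h_m(t))=e^{2i\omega t}L_j(h_m(0))$. By \eqref{triangular} and induction, the $\tilde h_l$ have no poles in $\CC_+$.

\textbf{Step 4. There is only one frequency.}
We claim that $\ord_\infty h_l\geq\omega$ and $\ord_\infty\tilde h_l\geq-\omega$ for all $l$. Let $\kappa_J$ be the least $\kappa\geq0$ such that
\[
\ord_\infty h_{m+j}\geq\omega-\kappa j,\qquad\ord_\infty\tilde h_{m+j}\geq-\omega-\kappa j,\qquad0\leq j\leq J.
\]
It is non-decreasing in $J$. If the claim fails, then $\kappa_{J_1}>0$ for some $J_1$. Choose an integer $d\geq\max\{1,\omega/\kappa_{J_1}\}$, then $J=\max\{J_1,J_0(m,d)\}$, and put $\kappa=\kappa_J$. Let $X_j$ and $Y_j$ be the residue classes at $\infty$ of
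\[
e^{i(\kappa j-\omega)t}h_{m+j}\qquad\text{and}\qquad e^{i(\kappa j+\omega)t}\tilde h_{m+j}.
\]
By (W) and \eqref{ordder}, the residue class of $e^{i(\kappa j-\omega)t}U_k^j$ is $\cU_{k,j}(X,Y,0)$. For $2d<j\leq J$, it vanishes on $\Sigma$ by \eqref{positive}. By the minimality of $\kappa$, this is again a solution to (S3). The claim follows.

By Lemma \ref{liouville}, each $e^{-i\omega t}h_l$ is constant. By (W), so is each $e^{-i\omega t}U_{k,n}$. Therefore \eqref{exp} shows that $Z=\partial_tw-i\omega w\in\cA(H^2)$ vanishes to infinite order at $x=0$. It solves
\[
(i\partial_t+\Delta)Z=-a\big(2w\tilde wZ+w^2\tilde Z\big),
\]
so $Z=0$ by Lemma \ref{ucp}. Thus $w(t)=e^{i\omega t}w(0)$, with $\omega\geq0$.
\end{proof}

\section{Proof of soliton resolution}

It remains to pass from non-radiative solutions to arbitrary bounded ones. As in \cite{P,T1}, we represent the outgoing part of the solution by its future and the incoming part by its past.

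\begin{proof}[Proof of Proposition \ref{compact}]
Write $F(t)=F(u(t))$. For a Schwartz function $f$, \eqref{tri} and the dispersive estimate give
\begin{equation}\label{L1}
|\langle F(t),e^{is\Delta}f\rangle|\lesssim_f\langle s\rangle^{-3/2}.
\end{equation}
Hence $e^{-it\Delta}u(t)$ converges weakly in $H^1$ to some $u_+$. The remainder $v(t)=u(t)-e^{it\Delta}u_+$ satisfies
\begin{equation}\label{duhamel}
v(t)=-i\int_0^\infty e^{-is\Delta}F(t+s)\,ds=e^{it\Delta}(u_0-u_+)+i\int_0^te^{is\Delta}F(t-s)\,ds,
\end{equation}
the first integral being a weak limit. Consequently,
\begin{multline*}
\nabla\Pi_Nv(t)=P^-e^{it\Delta}\nabla\Pi_N(u_0-u_+)\\
+i\int_0^tP^-e^{is\Delta}\nabla\Pi_NF(t-s)\,ds-i\int_0^\infty P^+e^{-is\Delta}\nabla\Pi_NF(t+s)\,ds.
\end{multline*}
Summing over high frequencies and using Lemma \ref{outgoing}, we get
\[
\|\nabla\Pi_{>N}v(t)\|_{L^2}\lesssim N^{\gamma-1}+\|\nabla\Pi_{>N}(u_0-u_+)\|_{L^2}.
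\]
At low frequencies, the conservation of mass gives $\|\nabla\Pi_{\leq N}v(t)\|_{L^2}\lesssim N$.

Now fix $N$. The first term in the formula for $\nabla\Pi_Nv(t)$ tends to zero as $t\to+\infty$. By Lemma \ref{outgoing}, the parts of the integrals with $s\geq T$ are uniformly small for large $T$. The parts with $s\leq T$ stay in a compact subset of $L^2$, because $\{\nabla\Pi_NF(t):t\geq0\}$ is precompact by \eqref{weak}. Thus $v(t_n)$ is precompact in $\dot H^1$ whenever $t_n\to+\infty$.

The functions $u(t_n+\cdot)$ are bounded in $H^1$ and uniformly Lipschitz in $H^{-1}$. Along a subsequence, $u(t_n+t)\rightharpoonup w(t)$ in $H^1$ for all $t\in\R$, where $w$ is bounded and weakly continuous. By \eqref{weak}, $w$ solves the equation. Free waves tend weakly to zero, so $v(t_n+t)\rightharpoonup w(t)$, and $v(t_n)\to w(0)$ in $\dot H^1$.

Finally, test \eqref{duhamel} at time $t_n+t$ against $e^{it\Delta}f$, using the first expression for $t>0$ and the second for $t<0$. Letting $n\to\infty$ and using \eqref{L1}, we obtain $|\langle w(t),e^{it\Delta}f\rangle|\lesssim_f\langle t\rangle^{-1/2}$. So $w$ is non-radiative.
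\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Omega$ be the set of limit points in $\dot H^1$ of $v(t)=u(t)-e^{it\Delta}u_+$ as $t\to+\infty$. By Proposition \ref{compact} and the continuity of $v$, it is non-empty, compact and connected, and it attracts $v(t)$ in $\dot H^1$. By Theorem \ref{rigidity}, $\Omega\subset\mathcal S$.

If $v(t_n)\to\phi\in\Omega$, then $u(t_n)\rightharpoonup\phi$ in $H^1$, so $M[\phi]\leq M[u_0]$. Interpolation with the $L^2$ bound gives \eqref{resolution}. Moreover,
\[
\|\nabla u(t_n)\|_{L^2}^2\to\|\nabla u_+\|_{L^2}^2+\|\nabla\phi\|_{L^2}^2,\qquad\int a|u(t_n)|^4\,dx\to\int a|\phi|^4\,dx,
\]
the second limit by \eqref{weak}. This proves the energy identity.

For $\phi\in\Omega$, equation \eqref{standing} and the inequalities of Hardy and Gagliardo-Nirenberg give
\[
\|\nabla\phi\|_{L^2}^2\leq\int a|\phi|^4\,dx\lesssim\|\nabla\phi\|_{L^2}^{3+\gamma}\|u_0\|_{L^2}^{1-\gamma}.
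\]
So the nonzero elements of $\Omega$ stay away from $0$ in $\dot H^1$. By connectedness, either $0\notin\Omega$ or $\Omega=\{0\}$. In the first case (ii) holds and (i) fails.

Suppose that $\Omega=\{0\}$, so that (ii) fails. Then $v(T)\to0$ in $\dot H^{1/2}\cap\dot H^1$, and the Strichartz and Sobolev inequalities give
\[
\|e^{i(t-T)\Delta}u(T)\|_{\mathcal Y([T,\infty))}\lesssim\|e^{it\Delta}u_+\|_{\mathcal Y([T,\infty))}+\|v(T)\|_{\dot H^{1/2}\cap\dot H^1}\to0.
\]
By \eqref{str}, we have $\|u\|_{\mathcal Y([T,T'])}\leq o(1)+C\|u\|_{\mathcal Y([T,T'])}^2$ as $T\to+\infty$, uniformly in $T'>T$. A continuity argument shows that $u\in\mathcal Y([T,\infty))$ for large $T$. Using \eqref{str} once more, $F(u)\in L^2_tW^{1,6/5}_x$ on $[T,\infty)$. Hence $e^{-it\Delta}u(t)$ converges strongly in $H^1$, which is (i).
\end{proof}

\end{document}
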